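\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Absence of embedded eigenvalues]
{Absence of embedded eigenvalues for almost all two-electron molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost all positions and charges of three or more nuclei, the
two-electron Coulomb Hamiltonian has no eigenvalue in its essential
spectrum. For two nuclei the same holds apart from the states of
symmetry $\Sigma^-$.
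\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $L$ nuclei with charges $\mathbf Z=(Z_1,\dots,Z_L)\in(0,\infty)^L$
be fixed at distinct points $\mathbf R=(R_1,\dots,R_L)$ of $\R^3$.
Two electrons at $x,y\in\R^3$ are described by
\begin{equation}\label{eq:H}
H=h_x+h_y+\frac1{|x-y|},\qquad
h=-\Delta-\sum_{l=1}^L\frac{Z_l}{|x-R_l|},
\end{equation}
where we have dropped the constant repulsion of the nuclei. The domain
of $H$ is $W^{2,2}(\R^6)$. No permutation symmetry is imposed, so
singlet and triplet states are both included. Let
$e_1<e_2\le e_3\le\cdots$ be the negative eigenvalues of $h$. By the HVZ
theorem \cite{RS}, the essential spectrum of $H$ is $[e_1,\infty)$.

Much is known about a square integrable solution of $H\psi=E\psi$ once
it is given. For instance, Fournais, M. and T. Hoffmann-Ostenhof and
\O stergaard S\o rensen \cite{FHHS} proved that its density is real
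analytic off the nuclei, whatever the value of $E\in\R$. For $E\ge e_1$
a more basic question comes first: are there any such solutions?
Without the electronic repulsion there are infinitely many, with
energies $e_i+e_j$. Physically one expects all of them to disappear by
the Auger effect, in which one electron falls to a lower level and the
other is ejected, unless a symmetry forbids this.

The rigorous theory is perturbative. Simon \cite{S} showed that an
embedded eigenvalue becomes a resonance at small coupling if the
coefficient in Fermi's Golden Rule is not zero. Agmon, Herbst and
Skibsted \cite{AHS} proved that non-threshold embedded eigenvalues are
generically absent, in the sense of Baire, when the potentials range
over an infinite dimensional space. See \cite{AHM,FMS} for later
developments. For the operator \eqref{eq:H} two difficulties remain:
\begin{itemize}
\item[i)] The repulsion is not small, and an embedded eigenvalue need
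not be close to any unperturbed level.
\item[ii)] There are infinitely many Golden Rule coefficients to be
checked, and only finitely many parameters to vary.
\end{itemize}
We overcome both for molecules. To our knowledge, embedded eigenvalues
have not previously been excluded on the whole essential spectrum for
any Hamiltonian of the form \eqref{eq:H}.

For $L=2$, a function has \emph{symmetry $\Sigma^-$} if it is invariant
under simultaneous rotations of $x$ and $y$ about the molecular axis and
odd under reflections in planes containing the axis.

\begin{thm}\label{thm:main}
Let $L\ge2$. The following holds for Lebesgue almost every
$(\mathbf R,\mathbf Z)\in\R^{3L}\times(0,\infty)^L$.
\begin{itemize}
\item[{\bf i)}] If $L\ge3$, then $H$ has no eigenvalue in
$[e_1,\infty)$.
\item[{\bf ii)}] If $L=2$, then every eigenfunction of $H$ with
eigenvalue in $[e_1,\infty)$ has symmetry $\Sigma^-$.
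\end{itemize}
\end{thm}

\begin{remark}[Spectral type]
The theorem includes threshold energies, and it puts no restriction on
the size of the charges or distances. Singular continuous spectrum is
absent by \cite{PSS}. So in case {\bf i)} the spectrum in $[e_1,\infty)$
is purely absolutely continuous, and every eigenfunction belongs to an
isolated eigenvalue and decays exponentially.
\end{remark}

\begin{remark}[The exception]
In a $\Sigma^-$ state neither electron can have axial angular momentum
zero. The essential spectrum in this symmetry class therefore starts
strictly above $e_1$. If $Z_1+Z_2>1$, the usual Rydberg series
accumulates there and gives infinitely many embedded eigenvalues of $H$.
Thus {\bf i)} is false for $L=2$.
\end{remark}

\begin{remark}[What is not proved]
We do not decide whether a given configuration, such as $\mathrm H_2$
with unit charges, lies in the exceptional null set. Atoms ($L=1$) are
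not covered, since Section \ref{sec:charges} needs a second nucleus.
Neither are three or more electrons, since Section \ref{sec:cont} uses
that the thresholds do not depend on the strength of the repulsion.
\end{remark}

{\it Organisation of the paper:}\\
We follow a persistent embedded eigenvalue to a limit where it can be
ruled out. Hillairet and Judge \cite{HJ} used a strategy of this kind
for hyperbolic triangles. In Section \ref{sec:cont} we switch off the
repulsion. This requires continuing the eigenvalue analytically through
thresholds, by an estimate proved in Appendix \ref{app}. In Section
\ref{sec:off} we switch off all nuclei but one, and arrive at a doubly
excited hydrogenic state which does not radiate. Section \ref{sec:auger}
shows that states of maximal angular momentum always radiate. Section
\ref{sec:charges} shows that the state selected by the vanishing nuclei
has such a component, and completes the proof.

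\section{Basic facts and notation}

We put $R_1=0$ and write $x=(x_1,x_2,x_3)$, $x_\pm=x_1\pm ix_2$,
$X=(x,y)$, $\langle X\rangle=(1+|X|^2)^{1/2}$ and $W=|x-y|^{-1}$.
If $L=2$, the axis is the $x_3$-axis. Let
\[
H(\lambda)=h_x+h_y+\lambda W,\qquad \cT=\{e_1,e_2,\dots\}\cup\{0\}.
\]
For $\lambda\ge0$, $\cT$ is the set of thresholds of $H(\lambda)$.

Fix $\sigma\in\{1,-1\}$. Let $\cH$ be the space of $\psi\in L^2(\R^6)$
with $\psi(y,x)=\sigma\psi(x,y)$ which, if $L=2$, are also orthogonal to
all $\Sigma^-$ functions. It reduces $H(\lambda)$, and we have to
exclude eigenfunctions in $\cH$. Define
\[
\delta(u)=\sup\{\alpha\ge0:\e^{\alpha|\cdot|}u\in L^2\},\qquad
\kappa(e)=\max(-e,0)^{1/2}.
\]

\begin{prop}[Froese and Herbst \cite{FH}]\label{prop:FH}
Let $\lambda\ge0$. If $\psi$ is an eigenfunction of $H(\lambda)$ with
eigenvalue $E$, then $E+\delta(\psi)^2\in\cT$. In particular $E\le0$.
If $\varphi$ is an eigenfunction of $h$ with eigenvalue $e$, then
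$e+\delta(\varphi)^2=0$.
\end{prop}

By elliptic regularity, exponential bounds for solutions hold in
$W^{2,2}$ as well. We use this without comment.

\begin{lemma}\label{lem:zero}
If $\varphi\in W^{2,2}_{\rm loc}$, $h\varphi=0$ and
$\langle x\rangle^{-1/2}\varphi\in L^2$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Let $K:\R^4\to\R^3$ be the Kustaanheimo--Stiefel map (see \cite{FHHS2}).
It satisfies $|K(z)|=|z|^2$,
$\Delta(\varphi\circ K)=4|z|^2(\Delta\varphi)\circ K$ and
$\|\varphi\circ K\|=c\,\||x|^{-1/2}\varphi\|$. So $u=\varphi\circ K$ is
in $L^2(\R^4)$ and solves $(\Delta+4\sum Z_l+O(|z|^{-2}))u=0$ near
infinity. By Kato's theorem \cite{K1}, an $L^2$ solution of
$(\Delta+k^2+o(|z|^{-1}))u=0$, $k>0$, vanishes near infinity. Since
$\varphi$ is analytic off the nuclei, $\varphi=0$.
\end{proof}

Hence the eigenvalues of $h$ are the $e_j$, and each eigenfunction of
$H(0)$ is a finite sum of products of eigenfunctions of $h$. Call it
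\emph{doubly excited} if the positive ground state $\varphi_1$ of $h$
does not occur as a factor. For such a $\Psi$, with eigenvalue $E$, put
$e=E-e_1$ and
\[
f_\Psi(y)=\int\frac{\varphi_1(x)\Psi(x,y)}{|x-y|}\,dx .
\]
We call $\Psi$ {\bf silent} if there is $u\in W^{2,2}(\R^3)$ with
\begin{equation}\label{eq:silent}
(h-e)u=f_\Psi,\qquad \delta(u)>\kappa(e).
\end{equation}
For $e>0$ this means that, to first order, $\Psi$ sends no wave into the
channel of $\varphi_1$. We need the notion for $e\le0$ too.

\section{Continuation of embedded eigenvalues}\label{sec:cont}

For $\tau\in(e_1,0)\setminus\cT$, let $Y_\tau$ be the set of
$(\lambda,E)\in[0,\infty)\times(-\infty,\tau)$ such that
$H(\lambda)\psi=E\psi$ for some $\psi\in\cH\setminus\{0\}$ with
$E+\delta(\psi)^2>\tau$.

\begin{lemma}\label{lem:local}
Let $\lambda_0\ge0$, $E_0<\tau$ and $a=(\tau-E_0)^{1/2}$. In a punctured
neighbourhood of $(\lambda_0,E_0)$, the set $Y_\tau$ is the part
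$\lambda\ge0$ of a finite (possibly empty) union of graphs of real
analytic functions $E(\lambda)$ with $E(\lambda_0)=E_0$. Each graph
carries eigenfunctions $\psi(\lambda)\in\cH\setminus\{0\}$ such that
$\e^{a\langle X\rangle}\psi(\lambda)$ is analytic at $\lambda_0$ with
values in $W^{2,2}$.
\end{lemma}

Note that $E_0$ may be a threshold. The proof is in Appendix \ref{app}.

\begin{prop}\label{prop:lambda}
Suppose that, for uncountably many $\lambda>0$, $H(\lambda)$ has an
eigenfunction in $\cH$ with eigenvalue $E\ge e_1$. Then $\cH$ contains a
non-zero silent state.
\end{prop}

\begin{proof}
Eigenfunctions with the same $E$ and different $\lambda$ satisfy
$\langle\psi,W\psi'\rangle=0$. As $W>0$ and $L^2$ is separable, each $E$
occurs for at most countably many $\lambda$. We may thus assume
$E\in(e_1,0)\setminus\cT$. By Proposition \ref{prop:FH},
$(\lambda,E)\in Y_\tau$ for any rational $\tau$ strictly between $E$ and
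the next threshold above it. So some $Y_\tau$ is uncountable, and by
Lemma \ref{lem:local} it contains an analytic graph.

Extend this graph within $Y_\tau$ as far to the left as possible. Along
it we have $E\ge2e_1$ and
$E'(\lambda)=\langle\psi,W\psi\rangle/\|\psi\|^2>0$. Hence $E(\lambda)$
has a limit $E_*<\tau$ at the left endpoint $\lambda_*$. By Lemma
\ref{lem:local} at $(\lambda_*,E_*)$, the function $E$ continues
analytically through $\lambda_*$. Therefore $\lambda_*=0$.

Take $\psi(\lambda)$ from Lemma \ref{lem:local} at $(0,E_*)$, and put
$u(\lambda)=\int\varphi_1(x)\psi(\lambda)(x,\cdot)\,dx$. Then
\begin{equation}\label{eq:channel}
(h-E(\lambda)+e_1)u(\lambda)=-\lambda\int\varphi_1W\psi(\lambda)\,dx .
\end{equation}
Both $u(0)$ and $u'(0)$ decay at least at the rate
$(\tau-E_*)^{1/2}>\kappa(E_*-e_1)$. Proposition \ref{prop:FH} gives
$u(0)=0$. By the exchange symmetry, $\Psi=\psi(0)$ is doubly excited.
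Differentiating \eqref{eq:channel} at $\lambda=0$ gives
\eqref{eq:silent} with $u=-u'(0)$.
\end{proof}

\section{Switching off the other nuclei}\label{sec:off}

Fix $z_2,\dots,z_L>0$ and consider, for $\varepsilon\ge0$,
\begin{equation}\label{eq:heps}
h_\varepsilon=-\Delta-\frac2{|x|}-\varepsilon U,\qquad
U=\sum_{l=2}^L\frac{z_l}{|x-R_l|}.
\end{equation}

\begin{lemma}\label{lem:branches}
There are orthonormal eigenfunctions $\varphi_j(\varepsilon)$ of
$h_\varepsilon$, with eigenvalues $e_j(\varepsilon)<0$, which are
analytic on all of $[0,\infty)$ and span all eigenspaces for every
$\varepsilon$. Here $j=1$ is the ground state, and the others need not
be ordered.
\end{lemma}

\begin{proof}
By analytic perturbation theory \cite{K2} it suffices to show that no
branch tends to $0$ at a finite value of $\varepsilon$. We claim that,
for bounded $\varepsilon$, all eigenfunctions satisfy
\begin{equation}\label{eq:virial}
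\|\langle x\rangle^{-1/2}\varphi\|^2\le C|e|\,\|\varphi\|^2 .
\end{equation}
With local elliptic estimates this gives
$|e'|=\langle\varphi,U\varphi\rangle/\|\varphi\|^2\le C|e|$, which is
enough.

Let $Z$ be the total charge and $w=\chi\varphi$, where $\chi$ is smooth,
$0$ near the nuclei and $1$ near infinity. Then
$g=(-\Delta-Z/|x|-e)w$ satisfies
$\||x|g\|\le C\|\langle x\rangle^{-1}\varphi\|$. Integration by parts
gives
\begin{align*}
2\Re\langle(x\cdot\nabla+1)w,g\rangle&=\|\nabla w\|^2+e\|w\|^2,\\
\Re\langle w,g\rangle&=\|\nabla w\|^2-Z\||x|^{-1/2}w\|^2-e\|w\|^2 .
\end{align*}
The first identity bounds $\|\nabla w\|$, and the second then yields
\[
\|\langle x\rangle^{-1/2}\varphi\|^2\le
C|e|\,\|\varphi\|^2+C\|\langle x\rangle^{-1}\varphi\|^2 .
\]
Suppose \eqref{eq:virial} fails along a sequence, normalised so that its
left side is $1$. Then $e\to0$ and
$\|\langle x\rangle^{-1}\varphi\|\ge c>0$. By local compactness a
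subsequence converges to a non-zero solution of
$h_\varepsilon\varphi=0$ with $\langle x\rangle^{-1/2}\varphi\in L^2$.
This contradicts Lemma \ref{lem:zero}.
\end{proof}

The next lemma is also proved in Appendix \ref{app}.

\begin{lemma}\label{lem:one}
Let $e(\varepsilon)$ be real analytic near $\varepsilon_0\ge0$. Let
$f_i(\varepsilon)$ be finitely many functions such that
$\e^{b|y|}f_i(\varepsilon)$ is analytic in $L^2(\R^3)$, where
$b>\kappa(e(\varepsilon_0))$. Consider the set of $\varepsilon\ge0$ for
which
\[
(h_\varepsilon-e(\varepsilon))u=\sum c_if_i(\varepsilon),\qquad
\delta(u)>\kappa(e(\varepsilon)),
\]
has a solution with $c\ne0$. If this set accumulates at $\varepsilon_0$,
it contains a neighbourhood of $\varepsilon_0$ in $[0,\infty)$.
\end{lemma}

Let $\cV_n=\ker(h_0+n^{-2})$, with orthogonal projection $P_n$. Let
$\mathcal E_E$ be the sum of the $\cV_n\otimes\cV_{n'}$ with $n,n'\ge2$
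and $n^{-2}+n'^{-2}=-E$. It is finite dimensional. Let $\cS_E$ be the
subspace of states in $\mathcal E_E\cap\cH$ which are silent for $h_0$.
On $\cV_n\otimes\cV_{n'}$ define
\[
M(U)=P_nUP_n\otimes1+1\otimes P_{n'}UP_{n'} .
\]

\begin{prop}\label{prop:eps}
Suppose that, for uncountably many $\varepsilon$, $\cH$ contains a
non-zero state which is silent for $h_\varepsilon$. Then some $\cS_E$
contains an eigenvector of $M(U)$.
\end{prop}

\begin{proof}
Group the pairs $(i,j)$, $i,j\ge2$, into classes according to the
function $E(\varepsilon)=e_i(\varepsilon)+e_j(\varepsilon)$. Each class
is finite, and outside a countable set of $\varepsilon$ different
classes have different energies. For a given class, let
$\mathcal F(\varepsilon)$ be the intersection of $\cH$ with the span of
its products $\varphi_i(\varepsilon)\otimes\varphi_j(\varepsilon)$. The
projections onto these two spaces commute (by continuity also at the
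exceptional $\varepsilon$), so $\mathcal F(\varepsilon)$ has analytic
local bases. For some class, $\mathcal F(\varepsilon)$ contains a
non-zero silent state for uncountably many $\varepsilon$.

A product contributes $(\varphi_1\varphi_i*|\cdot|^{-1})\varphi_j$ to
$f_\Psi$. The first factor is analytic in $L^\infty$. By the
Combes--Thomas argument \cite{CT}, $\e^{b|y|}\varphi_j$ is analytic in
$L^2$ for $b<\kappa(e_j)$. Also $\kappa(E-e_1)<\kappa(e_j)$, because
$e_i>e_1$. So Lemma \ref{lem:one} applies at every point of
$[0,\infty)$. By connectedness, $\mathcal F(0)$ contains a non-zero
silent state. First order perturbation theory gives $M(U)=-E'(0)$ on
$\mathcal F(0)$.
\end{proof}

\section{States of maximal angular momentum radiate}\label{sec:auger}

In this section $h=h_0$ and $r=|x|$. Every $\varphi\in\cV_n$ has the form
\[
\varphi=\e^{-r/n}\sum_{l<n}p_{nl}(r)\varphi_{[l]}(x),
\]
where $\varphi_{[l]}$ is a homogeneous harmonic polynomial of degree $l$,
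and $p_{nl}$ is the Laguerre polynomial $L^{2l+1}_{n-l-1}(2r/n)$
normalised by $p_{nl}(0)=1$. We regard $\varphi_{[l]}$ as an element of
the integral domain $\mathcal R=\mathbb C[x]/(x_1^2+x_2^2+x_3^2)$. Then
$\sum_l\varphi_{[l]}$ is obtained by writing $\e^{r/n}\varphi$ as a
polynomial in $x$ and $r$ and setting $r=0$.

For $\varphi\in\cV_n$ and $\varphi'\in\cV_{n'}$ put
$[\varphi,\varphi']=\varphi\otimes\varphi'+\sigma\varphi'\otimes\varphi$
and
\[
B(\varphi,\varphi')=
\begin{cases}
\varphi_{[n-1]}\varphi'_{[n-2]}-\varphi_{[n-2]}\varphi'_{[n-1]}
 &\text{if }n=n',\ \sigma=-1,\\
\varphi_{[n-1]}\varphi'_{[n'-1]}&\text{otherwise.}
\end{cases}
\]

\begin{prop}\label{prop:auger}
Let $n,n'\ge2$, $\varphi^i\in\cV_n$ and $\varphi'^i\in\cV_{n'}$. If
$\sum_i[\varphi^i,\varphi'^i]$ is silent, then
$\sum_iB(\varphi^i,\varphi'^i)=0$ in $\mathcal R$.
\end{prop}

\begin{proof}
Let $n=l+1\le n'=l'+1$, $a=1/n$, $b=1/n'$ and $k^2=1-a^2-b^2$. There are
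three cases:
\[
\text{(I) }\sigma=1;\qquad \text{(II) }\sigma=-1,\ n<n';\qquad
\text{(III) }\sigma=-1,\ n=n'.
\]
Put $J=l+l'$ in (I) and (II), and $J=2l-1$ in (III).

{\bf Step 1, reduction to an integral.}
The form $B$ maps the span of the $[\varphi,\varphi']$ equivariantly to
the degree $J$ part of $\mathcal R$. This irreducible representation of
$O(3)$ occurs exactly once in the span. The silent states form an
invariant subspace. It therefore suffices to show that the highest
weight vector is not silent. This vector is
\[
[x_+^l\e^{-ar},x_+^{l'}\e^{-br}]\ \text{ in (I), (II)},\qquad
[x_+^l\e^{-ar},x_+^{l-1}(r-ln)\e^{-ar}]\ \text{ in (III)}.
\]

Let $x_+^JF(r)$, $F(0)=1$, be the regular solution of $(h_0-k^2)u=0$.
By the radial equation, $G(s)=\int_0^\infty\e^{-sr}r^{2J+1}F\,dr$
satisfies $(s^2+k^2)G'=(2-(2J+2)s)G$. Hence
\[
g(s):=\int_0^\infty\e^{-sr}r^{2J+2}F\,dr
=c\,\frac{(J+1)s-1}{(s^2+k^2)^{J+2}}
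\exp\int_0^s\frac{2\,dt}{t^2+k^2},\qquad c>0 .
\]
Below we write $f_\Psi=x_+^J\int\e^{-sr}d\omega(s)$ with a signed measure
$\omega$. By Green's formula, \eqref{eq:silent} would imply
$\int g\,d\omega=0$. We show that this integral is not zero.

The decaying solution of $-\Delta(x_+^jv_j)=x_+^j\e^{-\gamma r}$ is
\begin{equation}\label{eq:v}
v_j(r)=(2j+2)\gamma^{-2j-3}\int_0^\gamma t^{2j}\e^{-tr}\,dt
-\gamma^{-2}\e^{-\gamma r}.
\end{equation}
Recall that $\varphi_1=c\,\e^{-r}$. Put $s_1=1+a+b$,
$\gamma_j=1+1/(j+1)$ and
\[
w_j(s)=(2j+2)\gamma_j^{-2j-3}(s-s_1+\gamma_j)_+^{2j},\qquad
D_j=\int_b^{s_1}w_jg\,ds-\gamma_j^{-2}g(s_1).
\]
In (I) and (II), $\int g\,d\omega$ is a positive multiple of
$D_l+\sigma D_{l'}$.

In (III), $f_\Psi$ is a multiple of
$x_+^J\e^{-ar}\{(r-ln)v_l+(\partial_\gamma+ln)v_{l-1}\}$ at
$\gamma=1+a$. Insert \eqref{eq:v} and integrate the term $rv_l$ by
parts. All multiples of $\e^{-\gamma r}$ and $r\e^{-\gamma r}$ cancel,
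and $\int g\,d\omega$ is a positive multiple of
\[
D=\int_0^{l+2}t^{2l-2}\big(l^2+l-1-(t-1)^2\big)\,g(a+at)\,dt .
\]

{\bf Step 2, the shape of $g$.}
For $s>1/(J+1)$, $g'$ has the sign of
\[
Q(s)=(J+1)(s^2+k^2)-2((J+2)s-1)((J+1)s-1).
\]
This quadratic is concave, and positive at $1/(J+1)$. So $g$ first
increases and then decreases. Leaving aside (III) with $l=1$, we claim
\begin{equation}\label{eq:ratio}
\frac{g(b)}{g(1+b)}>1,\qquad\text{and}\quad
\frac{g(b)}{g(1+b)}>\frac{4+3a}{1+3a}\ \text{ in (II)}.
\end{equation}
Since $\int_b^{1+b}2\,(t^2+k^2)^{-1}dt\le\int_0^12\,(t^2+3/4)^{-1}dt<2$,
\[
\frac{g(b)}{g(1+b)}\ge\e^{-2}\,\frac{(J+1)b-1}{(J+1)b+J}
\Big(\frac{2+2b-a^2}{1-a^2}\Big)^{J+2}.
\]
The last bracket is at least $2(1+b)$, and at least $\frac73(1+b)$ if
$l=1$. Also $(1+b)^{J+1}>\e$. This gives the lower bounds
\[
\frac{(7/3)^{J+2}}{\e(J^2+1)},\qquad
\frac{2^{J+3}}{\e(J^2+1)},\qquad
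\frac{2^{2l+1}(1+a)(l-1)}{\e(2l^2+3l-1)} .
\]
The first holds in (I), (II) for $l=1$. It exceeds $2$ for $J=2$ and
$2.5$ for $J\ge3$. The second holds in (I), (II) for $l\ge2$. It exceeds
$2.7$ for $J\ge4$ and $5$ for $J\ge6$. The third holds in (III) and
exceeds $1.2$ for $l\ge2$. The number $(4+3a)/(1+3a)$ is $2.2$ for
$l=1$, is $2.5$ for $l=2$, and is always less than $4$. This proves
\eqref{eq:ratio}. Consequently, for every $s_0\ge1+b$,
\begin{equation}\label{eq:level}
g\ge g(s_0)\ \text{on }[b,s_0],\qquad
g\le g(s_0)\ \text{on }[s_0,s_1].
\end{equation}

{\bf Step 3, case (I).}
We have $\int_b^{s_1}w_j=\frac{2j+2}{2j+1}\gamma_j^{-2}$ for $j=l,l'$.
So \eqref{eq:level} with $s_0=s_1$ gives $D_l>0$ and $D_{l'}>0$.

{\bf Step 4, case (II).}
Let $\theta(s)=1+3(s_1-s)$. As $s_1^2+k^2=2(1+a)(1+b)\le4$ and
$J+2=1/a+1/b$, we have
\[
-\frac{g'(s_1)}{g(s_1)}
=\frac{(J+2)s_1-1}{(1+a)(1+b)}-\frac{J+1}{(J+1)s_1-1}
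>\frac{J+5}2-1\ge3 .
\]
On $[1/(J+1),s_1]$, $(g/\theta)'$ has the sign of the cubic
$\theta Q+3((J+1)s-1)(s^2+k^2)$. The cubic has positive leading
coefficient, is positive at the left endpoint and negative at the right
one. It thus has exactly one zero between them. By \eqref{eq:ratio},
$g/\theta$ therefore also satisfies \eqref{eq:level}.

The quotient $w_{l'}/w_l$ is non-decreasing. Put $t=n'/n-1\ge1/n$. The
elementary bounds $2<(2n+1)\log(1+1/n)<2+1/(6n(n+1))$ give
\[
\frac{w_{l'}}{w_l}(1+b)
=(1+t)(1-bt)^{2l'}\frac{\gamma_l^{2n+1}}{\gamma_{l'}^{2n'+1}}
\le\exp\Big(t-\frac{4t}3+\frac1{6n(n+1)}\Big)<1 .
\]
So there is $s_0\in[1+b,s_1]$ with $w_l\ge w_{l'}$ on $(b,s_0)$ and
$w_l\le w_{l'}$ on $(s_0,s_1)$. Since $\gamma_{l'}<\gamma_l$,
\[
D_l-D_{l'}\ge\int_b^{s_1}(w_l-w_{l'})g\,ds
\ge\frac{g(s_0)}{\theta(s_0)}\int_b^{s_1}(w_l-w_{l'})\theta\,ds .
\]
One computes $\int w_l\theta=1+(3a^2+a^3)/(2+3a-a^3)$, and likewise for
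$l'$ with $b$ in place of $a$. This function increases strictly on
$(0,1/2]$. Hence $D_l>D_{l'}$.

{\bf Step 5, case (III).}
The polynomial in $D$ changes sign once, from plus to minus, at a point
$t_0\ge n$. Its integral is $(l+2)^{2l}(l-1)/(l(4l^2-1))$. For $l\ge2$,
\eqref{eq:level} with $s_0=a+at_0$ gives $D>0$.

For $l=1$ write $g((1+t)/2)=tq(t)/(1+t^2)$. Then
\[
\frac{q'}q=-\frac{2(1-t^2+2t^3)}{(1+t^2)(t^2+2t+3)}<0\qquad(t\ge0).
\]
Therefore
\[
\frac D{q(2)}\ge\int_0^3\frac{t^2(2-t)}{1+t^2}\,dt
=\frac32-2\arctan3+\frac12\log10>0.15 .\qedhere
\]
\end{proof}

\section{Hydrogenic states in the field of point charges}
\label{sec:charges}

Let $U_R=|x-(0,0,R)|^{-1}$, $R>0$. The operator $P_nU_RP_n$ is
diagonalised by the spheroidal eigenfunctions of Coulson and Robinson
\cite{CR}. We recall their construction and prove the two non-degeneracy
properties that we need. A \emph{label} is a triple $\alpha=(n,l,m)$ with
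$n\ge2$ and $0\le m\le l<n$. We put $N=n-m-1$.

\begin{lemma}\label{lem:spheroidal}
The space $\cV_n$ has an orthogonal basis
\begin{equation}\label{eq:sph}
\varphi_\alpha^\pm=x_\pm^m\,\e^{-r/n}\prod_{i=1}^N
\Big(x_3-t_ir+\frac R2(t_i^2-1)\Big)
\end{equation}
(one function if $m=0$), with real $t_i=t_i(\alpha,R)$, such that
$P_nU_R\varphi_\alpha^\pm=\mu_\alpha\varphi_\alpha^\pm$. Put
$\rho_\alpha=\frac R2\sum_i(t_i^2-1)$. For all but countably many $R$:
\begin{itemize}
\item[{\bf i)}] $\rho_\alpha\ne\rho_\beta$ if $\alpha\ne\beta$ have the
same $n$;
\item[{\bf ii)}] $\mu_\alpha+\mu_\beta=\mu_{\alpha'}+\mu_{\beta'}$ only
if $\{\alpha,\beta\}=\{\alpha',\beta'\}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1, separation of variables.}
Let $r'=1/U_R$, $\xi=(r+r')/R$, $\eta=(r-r')/R$, and let $\vartheta$ be
the azimuth. The product $S(\xi)S(\eta)\e^{\pm im\vartheta}$ solves
$(h_0+n^{-2})\varphi=0$ if $S$ is an eigenfunction of
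\[
T=\partial_t(t^2-1)\partial_t-\frac{m^2}{t^2-1}+Rt-\frac{R^2t^2}{4n^2}.
\]
The operator $T$ preserves the space of
$S=(t^2-1)^{m/2}\e^{-Rt/2n}p(t)$ with $p$ a polynomial of degree at most
$N$. On this space it is symmetric both in $L^2(-1,1)$ and in
$L^2(1,\infty)$. By Sturm theory its $N+1$ eigenvalues are simple. As the
eigenvalue grows, the number of zeros increases strictly in $(-1,1)$ and
decreases strictly in $(1,\infty)$. Thus for $j=0,\dots,N$ there is one
eigenfunction with $p=\prod(t-t_i)$ having $j$ zeros in $(-1,1)$ and
$N-j$ in $(1,\infty)$. This gives \eqref{eq:sph}, with $l=m+j$. Put
\[
\nu=2j-N=2l-m-n+1 .
\]
Note that $(n,l,\nu)$ determines the label.

The volume element is proportional to $\xi^2-\eta^2$, and
$(\xi^2-\eta^2)U_R=2(\xi+\eta)/R$. Different $S$ are orthogonal on both
intervals. So the functions \eqref{eq:sph} are orthogonal and diagonalise
$U_R$, with
\[
\mu_\alpha=\frac2R\,\frac{X_1Y_0+X_0Y_1}{X_2Y_0-X_0Y_2},\qquad
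X_i=\int_1^\infty t^iS^2dt,\quad Y_i=\int_{-1}^1t^iS^2dt .
\]
The coefficients of $p$ are algebraic functions of $R$, analytic for
$R>0$. So are $\e^{R/n}X_i$ and $\e^{-R/n}(X_i+Y_i)$. Hence
$\mu_\alpha-\omega_\alpha$ and $\e^{2R/n}\omega_\alpha$ are algebraic,
where
\[
\omega_\alpha=-\frac4R\,\frac{X_0X_1}{X_2Y_0-X_0Y_2}.
\]
The sign of $\omega_\alpha$ is $(-1)^{m+1}$.

{\bf Step 2, the limits $R\to0$ and $R\to\infty$.}
Any limit in $\cV_n$ of the normalised functions \eqref{eq:sph} is
separated in spherical coordinates if $R\to0$, and in the parabolic
coordinates $r\pm x_3$ if $R\to\infty$. It is therefore one of the
standard eigenfunctions. Its $N$ simple nodal surfaces persist and
account for all the $t_i$.

As $R\to0$, the $j$ inner zeros thus tend to the zeros of the $m$'th
derivative of the Legendre polynomial of degree $l$. For the outer ones,
$Rt_i/2$ tends to the zeros of $p_{nl}$. Consequently
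\[
X_i\sim cR^{1-2n-i},\qquad
|Y_0|\sim c\,(l+m)!\,(l-m)!\,R^{-2(n-l-1)},
\]
with positive constants $c$ independent of $m$. The zeros of $L_q^\beta$
have sum $q(q+\beta)$ and sum of squares $q(q+\beta)(2q+\beta-1)$. We
obtain
\begin{equation}\label{eq:small}
|\omega_\alpha|\sim\frac{c_{nl}R^{-2l-1}}{(l+m)!\,(l-m)!},\qquad
R\rho_\alpha\to n^2(n-1)\big(n(n-1)-l(l+1)\big).
\end{equation}

As $R\to\infty$, the numbers $R(1+t_i)/n$ for the inner zeros tend to the
zeros of $L_j^m$. The numbers $R(t_i-1)/n$ for the outer zeros tend to
those of $L^m_{N-j}$. Hence, up to factors bounded above and below,
$X_0$ and $X_1$ are $\e^{-R/n}R^{-m-1-2(N-j)}$, $|Y_0|$ is
$\e^{R/n}R^{-m-1-2j}$, and $X_2Y_0-X_0Y_2$ is $X_0Y_0/R$. The mean of
$x_3$ in the parabolic state is $3n\nu/2$ (the linear Stark effect). Thus
\begin{equation}\label{eq:large}
\begin{gathered}
|\omega_\alpha|\asymp\e^{-2R/n}R^{2\nu},\qquad
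\rho_\alpha\to-n(n-1)\nu,\\
\mu_\alpha=R^{-1}+\tfrac32n\nu R^{-2}+o(R^{-2}).
\end{gathered}
\end{equation}

{\bf Step 3, conclusion.}
By analyticity it suffices to exclude identities in $R$. For given $n$,
the two limits of $\rho_\alpha$ determine $l$ and $\nu$. This proves
{\bf i)}.

Suppose $\mu_\alpha+\mu_\beta\equiv\mu_{\alpha'}+\mu_{\beta'}$ for two
different pairs. Distinct real exponentials are linearly independent
over the algebraic functions. So the terms $\omega$ with a given $n$
must cancel among themselves. As $(l+m)!\,(l-m)!$ increases strictly with
$m$, \eqref{eq:small} shows that for given $n$ the leading term of
$|\omega|$ at $R=0$ determines the label. In particular different labels
have different $\mu$, so no label occurs on both sides. Equal labels on
the same side add up. Hence:
\begin{quote}
$(*)$ among terms with the same $n$, the leading term of one $\omega$ at
$R=0$ cannot be cancelled by a single other one.
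\end{quote}
It follows that all four labels have the same $n$.

For fixed $n$, the sign of $\omega$ depends only on $\nu$. By
\eqref{eq:large} the largest $\nu$ must then occur on both sides, say
$\nu_\alpha=\nu_{\alpha'}$. The $R^{-2}$ term of $\mu$ gives
$\nu_\beta=\nu_{\beta'}$. So $l_\alpha\ne l_{\alpha'}$ and
$l_\beta\ne l_{\beta'}$, and the largest $l$ occurs at most twice. This
contradicts \eqref{eq:small} and $(*)$.
\end{proof}

\begin{prop}\label{prop:finite}
For almost all $(R_l,z_l)_{l\ge2}$ in \eqref{eq:heps}, no $\cS_E$
contains an eigenvector of $M(U)$.
\end{prop}

\begin{proof}
There are countably many $E$, so fix one. Let $R$ be as in Lemma
\ref{lem:spheroidal}.

{\bf Step 1, $L=2$.}
We show that every silent eigenvector of $M(U_R)$ with exchange symmetry
$\sigma$ has symmetry $\Sigma^-$. By Lemma \ref{lem:spheroidal}~{\bf ii)},
each eigenspace is spanned by the $[\varphi_\alpha^\pm,\varphi_\beta^\pm]$
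(independent signs) for a single pair $\{\alpha,\beta\}$. Its silent
subspace is invariant under axial rotations and reflections. If it is not
contained in the $\Sigma^-$ functions, it therefore contains a non-zero
vector of one of the forms
\begin{itemize}
\item $[\varphi_\alpha^\pm,\varphi_\beta^\pm]$, with non-zero axial
angular momentum;
\item $[\varphi_\alpha^+,\varphi_\beta^-]+[\varphi_\alpha^-,\varphi_\beta^+]$,
with $m_\alpha=m_\beta$.
\end{itemize}
If $\sigma=-1$, such a vector can be non-zero only for $\alpha\ne\beta$.
Setting $r=0$ in \eqref{eq:sph} gives
\begin{equation}\label{eq:top}
(\varphi_\alpha^\pm)_{[n-1]}=x_\pm^mx_3^N,\qquad
x_3(\varphi_\alpha^\pm)_{[n-2]}=\rho_\alpha x_\pm^mx_3^N .
\end{equation}
So on each of these vectors $B$ is a monomial in $x_+,x_-,x_3$, times
$1$ or $2$, and times $\rho_\beta-\rho_\alpha$ if $n=n'$ and $\sigma=-1$.
This is non-zero in $\mathcal R$, contrary to Proposition
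\ref{prop:auger}.

{\bf Step 2, $L\ge3$.}
Let $\Pi$ project onto the orthogonal complement of $\cS_E$ in
$\mathcal E_E\cap\cH$. The space $\cS_E$ contains an eigenvector of $M(U)$
exactly when $\Psi\mapsto(\Pi M(U)^j\Psi)_{0\le j<\dim\mathcal E_E}$ is not
injective. The matrix of $M(U)$ is real analytic on the connected set
$z_l\in\R$, $R_l\ne0$. It is thus enough to find one good $U$. We take
$U=U_R+zw$, where $w=|x-p|^{-1}$ and $p$ lies in the plane $x_2=0$.

Suppose there are silent unit eigenvectors along a sequence $z\to0$.
A limit $\Psi$ is a silent eigenvector of $M(U_R)$. It is also an
eigenvector of the compression of $M(w)$ to that eigenspace. By Step 1,
$\Psi$ is a multiple of $[c_\alpha,s_\beta]-[s_\alpha,c_\beta]$, where
$m_\alpha=m_\beta=m\ge1$ and $c_\alpha,s_\alpha$ are the normalised real
and imaginary parts of $\varphi_\alpha^+$.

We use the following fact. The Newton potential of a non-zero sum of
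products of hydrogenic eigenfunctions is not identically zero, and is
analytic off the origin. If the sum has a definite axial angular
momentum, the potential is therefore non-zero at almost every $p$ in our
plane.

First let $\alpha\ne\beta$. By the mirror symmetry, $[c_\alpha,s_\beta]$
and $[s_\alpha,c_\beta]$ are eigenvectors of the compression. Their
eigenvalues differ by
$\int w\,\{(c_\alpha+is_\alpha)^2-(c_\beta+is_\beta)^2\}$. This is non-zero
for almost every $p$, and then $\Psi$ is not an eigenvector.

Now let $\alpha=\beta$. Then $\sigma=-1$, and $\Psi$ is a multiple of
$[\varphi_\alpha^+,\varphi_\alpha^-]$, which spans its eigenspace. For
small $z$ the perturbed eigenvector is $[\varphi^+(z),\varphi^-(z)]$, where
\[
\varphi^\pm(z)=\varphi_\alpha^\pm-z\,\Gamma P_nw\varphi_\alpha^\pm+O(z^2)
\]
and $\Gamma$ is the reduced resolvent of $P_nU_RP_n$ at $\mu_\alpha$. By
Proposition \ref{prop:auger}, the $z$-derivative of
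$B(\varphi^+(z),\varphi^-(z))$ vanishes at $0$. Consider its component of
axial angular momentum $m+n-2$. The variation of $\varphi^+$ does not
contribute, since $2m+n-2>n-1$. So
$B(\varphi_\alpha^+,\Gamma\chi)=0$, where $\chi$ is the component of
$P_nw\varphi_\alpha^-$ with axial angular momentum $n-2$.

Such components form a two dimensional space. It has a basis vector
$\varphi_{\beta'}^+$ with $\beta'\ne\alpha$, and
$B(\varphi_\alpha^+,\Gamma\varphi_{\beta'}^+)\ne0$ by \eqref{eq:top} and
Lemma \ref{lem:spheroidal}. Hence
$\int w\,\overline{\chi_0}\,\varphi_\alpha^-=0$ for some $\chi_0\ne0$ in
that space which does not depend on $p$. This again fails for almost
every $p$. Choosing $p$ outside finitely many null sets, we find that $U$
is good for all small $z\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal B$ be the set of $(\mathbf R,\mathbf Z)$ with $R_1=0$ for
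which $H$ has an eigenfunction in $\cH$ with eigenvalue $E\ge e_1$. It is
the projection of a relatively closed set of quadruples
$(\mathbf R,\mathbf Z,E,\psi)$ with $\psi\in W^{2,2}$, $\|\psi\|=1$. So it
is a Suslin set, and in particular Lebesgue measurable.

Take $(R_l,z_l)_{l\ge2}$ as in Proposition \ref{prop:finite}. By
Proposition \ref{prop:eps}, for all but countably many $\varepsilon$
there is no non-zero silent state of $h_\varepsilon$ in $\cH$. Fix such
an $\varepsilon>0$. By scaling, the operator $H(\lambda)$ built from
$h_\varepsilon$ is unitarily equivalent to $\lambda^2H$ with nuclear data
\[
\big(\lambda\mathbf R,\ \lambda^{-1}(2,\varepsilon z_2,\dots,
\varepsilon z_L)\big).
\]
By Proposition \ref{prop:lambda}, these data lie outside $\mathcal B$ for
all but countably many $\lambda>0$. By Fubini's theorem, for some fixed
$\varepsilon>0$ they lie outside $\mathcal B$ for almost all
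$(\mathbf R,z,\lambda)$. For fixed $\varepsilon$ the passage from
$(\mathbf R,z,\lambda)$ to these data is a diffeomorphism. Hence
$\mathcal B$ is a null set, for both values of $\sigma$.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:local} and \ref{lem:one}}\label{app}

Call an operator \emph{semi-Fredholm} if it has closed range and finite
dimensional kernel. Suppose a holomorphic family of bounded operators
between Hilbert spaces is semi-Fredholm at one point. Nearby, its kernel
is isomorphic to that of a holomorphic Schur complement with finite
dimensional domain. The parameters with non-trivial kernel therefore form
an analytic set, defined by minors. Along a holomorphic curve in this
set, Cramer's rule and division by a power of the parameter give a
holomorphic kernel vector without zeros.

An ordinary exponential weight does not lead to such a family. Indeed,
after conjugation with $\e^{a|y|}$, the operator $-\Delta-\mu$ loses
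ellipticity at infinity in the partial waves $\ell$ with
$\ell^2/|y|^2\approx a^2+\mu$. We let the slope of the weight jump across
these values.

Let $\Lambda$ be multiplication by $\ell$ on spherical harmonics of degree
$\ell$. Let $\mu_1<\dots<\mu_q$ and $a>0$ satisfy $a^2+\mu_1>0$. For small
$d>0$ put $a_i=a+(q-i)d$ and
\[
s_i=\big(\mu_i+(a_i+d/2)^2\big)^{1/2},\qquad
G(r,\ell)=d\sum_{i=1}^q\log\big(1+\e^{r-\ell/s_i}\big).
\]
Then $s_1<\dots<s_q$, $0\le G\le qd(r+1)$ and $|\partial_\ell G|\le1$.
The first two $r$-derivatives of $G$ lie in $[0,qd]$. Put $F=ar+G$ and
\[
K=\e^{F(|y|,\Lambda)}(-\Delta)\e^{-F(|y|,\Lambda)} .
\]

\begin{lemma}[A priori estimate]\label{lem:apriori}
There are $C$ and $r_0$ such that $\|w\|\le C\|(K-\mu_j)w\|$ for all $j$
and all $w\in W^{2,2}(\R^3)$ supported in $\{|y|\ge r_0\}$.
\end{lemma}

\begin{proof}
In a partial wave, $K-\mu_j$ is $-(\partial_r-F')^2+\zeta(r)$ on
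$L^2(dr)$, where $\zeta=\ell(\ell+1)r^{-2}-\mu_j$. We claim that for large
$r$, uniformly in $\ell$,
\begin{equation}\label{eq:convex}
(F'-\Re\sqrt\zeta)^2+F''\ge c>0 .
\end{equation}
If $r$ is within a fixed distance of some $\ell/s_i$, then $F''\ge c$.
Otherwise let $s_i\le\ell/r\le s_{i+1}$, with $s_0=0$ and
$s_{q+1}=\infty$. If the fixed distance is large, then $|F'-a_i|<d/4$. On
the other hand $\Re(\ell^2/r^2-\mu_j)^{1/2}$ is at least $a_i+d/2$ for
$j\le i$, and at most $a_i-d/2$ for $j>i$. This proves \eqref{eq:convex}.

Suppose first that $w$ is supported in an interval of fixed length $T$
beyond $r_0$. If $\zeta\ge a_0^2+1$ there, take the real part of the
quadratic form. If not, $\zeta$ differs there from a constant $p^2$,
$\Re p\ge0$, by $o(1)$ as $r_0\to\infty$. For a function $m$ with constant
imaginary part,
\[
\|(\partial_r-m)w\|^2\ge\int\big((\Re m)^2+\Re m'\big)|w|^2dr .
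\]
Apply this to both factors of $(\partial_r-F'-p)(\partial_r-F'+p)$, using
$F'\ge a$ for the first and \eqref{eq:convex} for the second. This gives
the estimate with $C$ independent of $T$ and $\ell$, once $r_0\ge r_0(T)$.

For general $w$ use a quadratic partition of unity of scale $T$. The
commutators contribute $O(1/T)(\|w'\|+\|w\|)$, and the quadratic form gives
$\|w'\|\le C(\|(K-\mu_j)w\|+\|w\|)$. For large $T$ they are absorbed.
\end{proof}

The $j$'th term in the multipole expansion of $|x-y|^{-1}$ changes
$\Lambda_y$ by at most $j$. Hence, for $|x|\le|y|/4$ and $0\le t\le1$,
\begin{equation}\label{eq:multipole}
\big\|\e^{tG(|y|,\Lambda_y)}|x-y|^{-1}\e^{-tG(|y|,\Lambda_y)}\big\|
\le\frac1{|y|}\sum_{j\ge0}(2j+1)\Big(\frac\e4\Big)^j\le\frac C{|y|},
\end{equation}
in the operator norm on $L^2$ of the sphere of radius $|y|$.

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let the $\mu_i$ be the distinct numbers $E_0-e_j$ with $e_j<\tau$, and let
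$\tau_+$ be the first threshold above $\tau$. Take
$r_1\ge1+4\max|R_l|$. Let $0\le\chi(x,y)\le1$ be a smooth function of $|x|$
and $|y|$, homogeneous of degree $0$ at infinity, supported in
$\{|x|\le|y|/4,\ |y|\ge r_1\}$ and equal to $1$ on
$\{|x|\le|y|/8,\ |y|\ge2r_1\}$. Put
\begin{gather*}
\Phi=a\langle X\rangle+\chi(x,y)G(|y|,\Lambda_y)+\chi(y,x)G(|x|,\Lambda_x),\\
A(\lambda,E)=\e^\Phi(H(\lambda)-E)\e^{-\Phi}.
\end{gather*}
In each pair of partial waves $\Phi$ is a function of $|x|$ and $|y|$, with
$|\nabla\Phi|\le a+Cd$ and bounded second derivatives.

Outside the two cones $\Phi$ is scalar. In the cone $|x|\le|y|/4$ it
commutes with the nuclear potential of $x$. By \eqref{eq:multipole},
conjugation therefore changes the potentials only by bounded operators
which are $O(\langle X\rangle^{-1})$. These are compact from $W^{2,2}$ to
$L^2$. So $A:W^{2,2}\to L^2$ is a bounded holomorphic family. It respects
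$\cH$.

We show that $A(\lambda_0,E_0)$ is semi-Fredholm if $d$ is small. Drop the
compact terms and call the resulting operator $A_0$. If the claim fails,
there is a weakly null sequence with $\|v_n\|_{W^{2,2}}=1$ and
$A_0v_n\to0$. By local compactness we may assume that $v_n$ is supported in
$\{|X|\ge n\}$.

Choose $J\in C_0^\infty(\R)$ equal to $1$ on $[0,1]$. Put
$J_1=J(|x|/|X|^{1/2})$, $J_2=J(|y|/|X|^{1/2})$ and $J_0=1-J_1-J_2$. Their
derivatives tend to zero at infinity, so $A_0J_iv_n\to0$. On the support of
$J_0v_n$ the nuclear potentials are $o(1)$, and $\lambda_0W\ge0$. Therefore
\[
\Re\langle J_0v_n,A_0J_0v_n\rangle
\ge\big(-E_0-(a+Cd)^2-o(1)\big)\|J_0v_n\|^2 .
\]
Since $-E_0-a^2=-\tau>0$, we get $J_0v_n\to0$.

On the support of $J_1v_n$, the potential $W$, the nuclear potential of $y$
and the first two derivatives of $\Phi-F(|y|,\Lambda_y)$ are all $o(1)$.
Thus
\[
(h_x+K_y-E_0)J_1v_n\to0 .
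\]
This operator commutes with the spectral projections of $h_x$. On the
subspace $h_x\ge\tau_+$ its real part is at least
$\tau_+-E_0-(a+qd)^2$, which is positive for small $d$. On each of the
finitely many remaining eigenvectors of $h_x$, Lemma \ref{lem:apriori}
applies. So $J_1v_n\to0$, and likewise $J_2v_n\to0$. Since
$\|v\|_{W^{2,2}}\le C(\|A_0v\|+\|v\|)$, we have a contradiction.

Let $\mathcal Y\subset\mathbb C^2$ be the germ at $(\lambda_0,E_0)$ of the
analytic set where $A$ has a kernel in $\cH$. Its real points with
$\lambda\ge0$ are exactly those of $Y_\tau$. Indeed, for a point of $Y_\tau$,
Proposition \ref{prop:FH} gives $\delta(\psi)^2\ge\tau_+-E>(a+qd)^2$, so
$\e^\Phi\psi\in\ker A$. Conversely, $v\in\ker A\setminus\{0\}$ gives an
eigenfunction $\psi=\e^{-\Phi}v$ with $E+\delta(\psi)^2\ge\tau-|E-E_0|$. As
$\tau\notin\cT$, Proposition \ref{prop:FH} then gives
$E+\delta(\psi)^2>\tau$.

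For every real $\lambda$, $H(\lambda)$ is selfadjoint. So all points of
$\mathcal Y$ with real $\lambda$ have real $E$. Hence $\dim\mathcal Y\le1$,
and $\mathcal Y$ does not contain the line $\lambda=\lambda_0$. Its one
dimensional components are given by Puiseux series in $\lambda-\lambda_0$.
All their determinations are real on both sides of $\lambda_0$, so they are
power series (Rellich's argument, see \cite{K2}). The holomorphic kernel
vectors along them give $\psi(\lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:one}]
We first show, by the method of \cite{FH}, that for real $e$
\begin{equation}\label{eq:gap}
(h_\varepsilon-e)u=f,\quad\delta(u)>\kappa(e)
\qquad\Longrightarrow\qquad\delta(u)\ge\delta(f).
\end{equation}
Suppose $\delta(u)<\delta(f)$. Let $\rho=\alpha r+t\log(1+\eta r/t)$, where
$t>0$, $\eta>0$ is small and $\alpha$ is slightly less than $\delta(u)$.
Then $\alpha\le\rho'\le\alpha+\eta$ and $r|\rho''|\le\eta$. For
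$P=-(\partial_r-\rho')^2+\Lambda(\Lambda+1)r^{-2}-e$, and $w$ rapidly
decaying and supported in $r\ge1$, integration by parts gives
\begin{multline*}
2\Re\langle rw',Pw\rangle
=\|w'\|^2+\langle w,\Lambda(\Lambda+1)r^{-2}w\rangle\\
+\int\big\{4r\rho'|w'|^2+2r\rho''\Re(w'\overline w)
+(\rho'^2+e+2r\rho'\rho'')|w|^2\big\}.
\end{multline*}
Since $\alpha^2+e\ge c>0$, we get $\|w\|\le C\|r^{1/2}Pw\|$. Here $\eta$ and
$C$ can be chosen independently of $t$ and of $\alpha$ near $\delta(u)$.

Apply this to $w=r\e^\rho\chi u$, where $\chi$ cuts off a large ball. The
potential is $O(1/r)$ and is absorbed. If $\delta(u)+\eta<\delta(f)$,
letting $t\to\infty$ gives $\delta(u)\ge\alpha+\eta$. For $\alpha$ close to
$\delta(u)$ this is absurd, and \eqref{eq:gap} follows.

Now take $q=1$, $\mu_1=e(\varepsilon_0)$ and $\kappa(\mu_1)<a<a+d<b$. Put
$\Phi=a\langle y\rangle+\chi(|y|)G(|y|,\Lambda)$, with $\chi$ vanishing for
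$|y|\le r_1$ and equal to $1$ near infinity. By \eqref{eq:multipole} and
Lemma \ref{lem:apriori}, the family
\[
(v,c)\mapsto\e^\Phi(h_\varepsilon-e(\varepsilon))\e^{-\Phi}v
-\sum c_i\,\e^\Phi f_i(\varepsilon)
\]
is holomorphic, and semi-Fredholm at $\varepsilon_0$. For real
$\varepsilon\ge0$, a non-zero kernel vector has $c\ne0$ by Proposition
\ref{prop:FH}. Together with \eqref{eq:gap}, this shows that near
$\varepsilon_0$ the kernel is non-trivial exactly on the set in the lemma.
An analytic subset of a disc which accumulates at the centre is the whole
disc.
\end{proof}

\end{document}
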